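\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\sc Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Static relativistic fluids with a vacuum boundary]{Spherical symmetry of static relativistic fluids with a vacuum boundary, without an equation of state}
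\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a static, asymptotically flat solution of the Einstein--Euler equations with compactly supported matter is spherically symmetric, provided that the pressure and the density obey the trace energy condition $0\le p\le\rho/3$. No equation of state is assumed, the fluid region need not be connected, and the gravitational field need not be weak. In particular, two or more such fluid bodies can never be in static equilibrium. Earlier proofs of spherical symmetry compare the star with a spherical model built from its equation of state. Our proof has no comparison model. It rests on Witten's identity for a nonlinear Dirac system with one spinor for each thin layer of the gravitational potential.
\end{abstract}
\maketitle

\section{Introduction}

The relativistic Euler equations with a vacuum boundary are the basic model of a star. On Minkowski spacetime, a priori estimates for this problem were obtained in \cite{HSS,JLM} and local well-posedness in \cite{DIT}. Once the fluid is coupled to gravity it can remain at rest, and any account of its long-time behavior has to begin with a list of these equilibria.

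In Newtonian gravity the list is known. A static self-gravitating fluid is a round ball, whatever it is made of \cite{Lich}. The corresponding statement in general relativity is the \emph{fluid ball conjecture}. The known proofs require the whole configuration to obey one barotropic equation of state $\rho=\rho(p)$ with $\rho$ nondecreasing; see Sect.~\ref{SS:history}. This leaves out several bodies made of different materials, as well as bodies whose entropy or composition produces a density inversion.

In this article we prove the conjecture with no equation of state, for fluids that satisfy $0\le p\le\rho/3$. We do not treat larger pressures. There are three main difficulties. First, the reflection arguments of the Newtonian theory are not available, because the metric is one of the unknowns. Second, without an equation of state there is no spherical solution to compare with. Third, nothing is known in advance about the number, the topology or the shape of the equipotential surfaces.

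\subsection{The static equations}
We set the speed of light and the gravitational constant equal to $1$. Consider a spacetime $(\R\times M,-V^2dt^2+g)$, where $V>0$ and $g$ do not depend on $t$, containing a perfect fluid at rest with energy density $\rho$ and pressure $p$. The Einstein--Euler equations reduce to
\begin{subequations}\label{E:static}
\begin{align}
V\Ric_g&=\nabla_g^2V+4\pi(\rho-p)Vg,\\
\Delta_gV&=4\pi(\rho+3p)V,\\
V\,dp&=-(\rho+p)\,dV.\label{E:euler}
\end{align}
\end{subequations}
In particular, $g$ has scalar curvature $16\pi\rho$.

\subsection{Basic assumptions}

\noindent{\bf Assumption 1. Isolated system.}
We have $M=\R^3$, with coordinates $y$. The fields $g,V$ are locally $C^{1,1}$, the functions $\rho,p$ have compact support, and for some constant $\mathsf M$,
\[
V=1-\mathsf M|y|^{-1}+O_2(|y|^{-2}),\qquad g_{ij}=(1+2\mathsf M|y|^{-1})\delta_{ij}+O_2(|y|^{-2}).
\]
Here $O_2$ means that the expansion may be differentiated twice. This is the standard form of a static, asymptotically flat vacuum end \cite{BM}.

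\smallskip\noindent{\bf Assumption 2. Regularity of the matter.}
The pressure is Lipschitz. The density is bounded, and it is locally Lipschitz outside finitely many level sets of $V$.

This allows a liquid boundary, where $\rho$ jumps to zero, and a physical vacuum boundary as in \cite{HSS}, where $\rho$ vanishes like a power of the distance. It also allows interfaces between different materials.

\smallskip\noindent{\bf Assumption 3. Trace energy condition.}
We have $0\le p\le\rho/3$.

This condition holds for every ideal gas, whether classical or degenerate, for radiation, and for mixtures of these.

\subsection{Conformal formulation}
Define
\[
\gamma=V^2g,\qquad U=\log V,\qquad P=8\pi V^{-2}p,\qquad f=4\pi V^{-2}(\rho+3p).
\]
From now on all derivatives, norms and integrals refer to $\gamma$, and $R$ is its scalar curvature.

\begin{proposition}[\textbf{Conformal form of the equations}]
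We have $\gamma_{ij}=\delta_{ij}+O_2(|y|^{-2})$ and
\begin{equation}\label{E:conf}
\Ric=2\,dU\otimes dU-2P\gamma,\qquad \Delta U=f,\qquad dP=-2f\,dU,\qquad f\ge3P\ge0.
\end{equation}
In particular $R=2|\nabla U|^2-6P$.
\end{proposition}
\begin{proof}
Insert \eqref{E:static} in the identities $\Delta U=V^{-3}\Delta_gV$ and
\[
\Ric=\Ric_g-V^{-1}\nabla_g^2V+2\,dU\otimes dU-V^{-1}(\Delta_gV)g.
\]
The third relation is \eqref{E:euler}, and the fourth is Assumption~3.
\end{proof}

If $f\equiv0$, then $U\equiv0$ and the spacetime is Minkowski space. We exclude this case in the proofs. Then $\mathsf M>0$, and $U<0$ by the maximum principle.

\subsection{Notation}
We write $\nabla U=2w\nu$ with $w\ge0$ and $|\nu|=1$. Where $w=0$, the vector $\nu$ is arbitrary. A superscript $T$ denotes the part of a vector orthogonal to $\nu$. We put $\varpi=(1+|y|)^{-2}$, so that $w+\sqrt P\le C\varpi$. Pointwise relations are understood almost everywhere. Repeated indices refer to an orthonormal frame and are summed.

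The bracket $\la\cdot,\cdot\ra$ is the \emph{real} inner product of spinors. We normalize Clifford multiplication $\sigma(Z)=Z_i\sigma_i$ so that it is symmetric and $\sigma(Z)^2=|Z|^2$. Then $\sigma_{ik}=\sigma_i\sigma_k-\delta_{ik}$ is a skew operator, and it is antisymmetric in $i,k$. The Dirac operator is $D=\sigma_i\nabla_i$.

A \emph{multiplet} is a finite tuple of spinors, and all operations act on its components. For a multiplet-valued one-form $\Pi$ we set
\[
\cQ(\Pi)=\tfrac12|\Pi|^2-\tfrac12|\sigma_i\Pi_i|^2=-\tfrac12\la\Pi_i,\sigma_{ik}\Pi_k\ra .
\]
Let $\epsilon_0$ be a unit spinor with constant components in the orthonormalized coordinate frame, so that $\nabla\epsilon_0=O(|y|^{-3})$. Put $\Xi_0=(\epsilon_0,0,\dots,0)$ and
\[
\mathcal H=\R\,\Xi_0\oplus\dot H^1,
\]
where $\dot H^1$ is the completion of the compactly supported multiplets in the norm $\|\nabla\,\cdot\,\|_{L^2}$.

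Constants $C$ and those implied by $O(\cdot)$ depend only on the given solution. Two small parameters $\delta$ and $h$ appear later. Constants $C_\delta$ and those in $O_\delta(\cdot)$ may also depend on $\delta$, but never on $h$.

\subsection{Main result}

\begin{theorem}[Spherical symmetry]\label{T:main}
Every solution of \eqref{E:static} that satisfies Assumptions 1--3 is spherically symmetric. Unless it is Minkowski space, the fluid region $\{p>0\}$ is a ball about the center of symmetry, $V$ has no critical point other than the center, and the exterior is a Schwarzschild exterior.
\end{theorem}

Since a ball is connected, the theorem settles the static $n$-body problem for these fluids.

\begin{corollary}
Under Assumptions 1--3 there is no static configuration of two or more fluid bodies, whatever their masses, shapes, relative positions and equations of state.
\end{corollary}

\begin{remark}
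Theorem~\ref{T:main} involves no bound on the redshift, on the compactness or on the adiabatic index. It reduces the classification of these equilibria to the Tolman--Oppenheimer--Volkoff ordinary differential equations.
\end{remark}

\subsection{Methodology and outline of the paper}
The metric $\gamma$ has zero mass. Witten's identity \cite{Witten} therefore gives
\[
\int\cQ(\nabla\Xi)+\tfrac18R|\Xi|^2=0\qquad\text{for all }\Xi\in\mathcal H.
\]
If $R$ were nonnegative, a solution of $D\Xi=0$ would be parallel. But $\frac18R=w^2-\frac34P$ changes sign. Our plan is to add to the integrand the divergence of a nonlinear flux $\cF(\Xi)$, and to choose a Dirac equation for $\Xi$, in such a way that the new integrand is nonnegative up to small errors. Equality then yields conformal flatness.

The multiplet has the form $\Xi=(\epsilon,\xi,\zeta_1,\dots,\zeta_J)$. The spinor $\xi$ is coupled to $\epsilon$ with strength of order $\sqrt P$. It plays the role of the position vector, as in the spinorial proof of Alexandrov's theorem \cite{HMZ}, and the coupling pays for the term $-\frac34P$. As the pressure drops across the $j$th layer of level sets of $U$, part of $\xi$ is transferred to $\zeta_j$. The transfer is effected by a connection on the multiplet. Its cost is paid by the term containing $\Delta U$ in $\dv\cF$. Neither the mean curvature nor the topology of a level set enters the argument.

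The flux was found by requiring equality, in the limit of thin layers, for every spherical solution $\gamma=d\ell^2+r(\ell)^2g_{S^2}$. In the notation of Sect.~\ref{S:alg} such a solution corresponds to $S=\frac12(r'+1)$, $N=\frac12(r'-1)$, $|\xi|^2=\frac14r^2P$ and $\Theta=r|\nabla U|$. This is motivation only and is not used in the proof.

In Sect.~\ref{S:tech} we record Witten's identity and an existence lemma for nonlinear Dirac equations. Sect.~\ref{S:alg} contains the algebraic inequality on which the proof rests. We set up the spinor system in Sect.~\ref{S:system}. The rate of transfer varies along each level set, so the connection has curvature, and we control the resulting terms in Sect.~\ref{S:tan}. We derive the energy estimate in Sect.~\ref{S:energy} and prove Theorem~\ref{T:main} in Sect.~\ref{S:proof}.

\subsection{History of prior results}\label{SS:history}
The Newtonian theorem is due to Lichtenstein \cite{Lich}; for the method of moving planes see \cite{GNN}. In general relativity, Lindblom \cite{L80} showed that a static star with conformally flat spatial metric is spherical. The last step of our proof is a version of his result, which we prove at the regularity considered here.

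The idea of obtaining conformal flatness from the rigidity part of the positive mass theorem comes from Masood-ul-Alam and from Bunting and Masood-ul-Alam \cite{BM}. It led to proofs of spherical symmetry for uniform density \cite{L88}, and for equations of state that obey a differential inequality \cite{BS,LM}. Masood-ul-Alam \cite{M07} then used a Witten spinor to treat barotropic equations of state with $\rho$ a nondecreasing function of $p$, with no upper bound on $p/\rho$. See also \cite{CLR}. All of these works assume an equation of state. Theorem~\ref{T:main} neither contains the result of \cite{M07} nor is contained in it, and our proof does not use it.

For the static $n$-body problem, Beig and Schoen \cite{BSch} excluded bodies that are separated by a totally geodesic surface. Some hypothesis is needed, because static configurations of several elastic bodies exist \cite{AS}. Our corollary replaces separation by the assumption that the matter is a fluid.

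\section{Technical Lemmas}\label{S:tech}

\begin{lemma}[\textbf{Witten's identity}]\label{L:witten}
For every $\Xi\in\mathcal H$ we have $\int\cQ(\nabla\Xi)+\frac18R|\Xi|^2=0$.
\end{lemma}
\begin{proof}
By the Lichnerowicz formula, the integrand is the divergence of $-\frac12\la\Xi,\sigma_{ik}\nabla_k\Xi\ra$. If $\Xi$ is a multiple of $\Xi_0$ near infinity, this field is $O(|y|^{-3})$ and the integral vanishes. The general case follows by density and Hardy's inequality.
\end{proof}

\begin{lemma}[\textbf{Nonlinear Dirac equations}]\label{L:exist}
Let $\mathcal K(y,\Xi)$ be measurable in $y$, continuous and odd in $\Xi$, and bounded in norm by a constant times $\varpi|\Xi|$. Then $D\Xi=\mathcal K(y,\Xi)$ has a nonzero solution in $\mathcal H$.
\end{lemma}
\begin{proof}
On a complete asymptotically flat three-manifold with nonnegative scalar curvature, the Dirac operator is an isomorphism $\dot H^1\to L^2$ \cite{PT,Bartnik}. This applies to $g$. Under the usual identification of spinors, $D_g(V\psi)=V^2D\psi$, and multiplication by $V$ identifies the two spaces $\dot H^1$ by Hardy's inequality. Hence $D:\dot H^1\to L^2$ is an isomorphism.

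Multiplication by $\varpi$ is compact from $\mathcal H$ to $L^2$, so $\mathcal K:\mathcal H\to L^2$ is continuous and compact. The map
\[
\Xi=a\Xi_0+\Xi'\longmapsto\Xi'-D^{-1}\big(\mathcal K(\cdot,\Xi)-aD\Xi_0\big)
\]
is an odd compact perturbation of the identity. It sends the unit sphere of $\mathcal H$ into the closed hyperplane $\dot H^1$. By the Borsuk--Ulam theorem for compact fields \cite{GD}, such a map has a zero.
\end{proof}

\section{The Flux Function and the Basic Algebraic Estimate}\label{S:alg}

Let
\[
\mu_0(r)=\max\big\{1-r,\ \tfrac34-\tfrac38r,\ \tfrac25\big\}.
\]
The corners of $\mu_0$ are at $r=\frac25$ and $r=\frac{14}{15}$. For small $\delta>0$, let $\mu_\delta$ be the convolution of $\mu_0$ with an even mollifier supported in $[-\delta,\delta]$. It agrees with $\mu_0$ except within $\delta$ of the corners.

For numbers $S>0$ and $\phi>0$, $N\ge\phi^2$, we define
\begin{equation}\label{E:defs}
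\begin{gathered}
m=S\mu_\delta(N/S),\qquad n=\frac{S+N-m}{2m},\qquad \varphi=\frac\phi{\sqrt m},\qquad Y=\frac{N-\phi^2}m,\\
c=\min\Big\{\frac1{\sqrt3},\frac n{\sqrt{n^2+\varphi^2}}\Big\},\qquad s=\sqrt{1-c^2},\qquad \Theta=c\,(S+N-m)+2s\sqrt m\,\phi .
\end{gathered}
\end{equation}
Note that $\frac25S\le m\le S$, and that $\Theta=2m(cn+s\varphi)$. The number $c$ is the unique maximizer of $cn+\sqrt{1-c^2}\,\varphi$ on $[0,1/\sqrt3]$. Hence $\Theta$ is a $C^1$ function of $(S,N,\phi)$, and it may be differentiated with $c$ and $s$ held fixed.

In this section $w\ge0$, $P\ge0$ and $\omega\ge6$ are arbitrary numbers, $\nu\in\R^3$ is a unit vector, and $X\in\R^3$ satisfies
\begin{equation}\label{E:adm}
|X|^2\le Pm\,(N-\phi^2).
\end{equation}
Writing $m_S,m_N$ for the partial derivatives of $m$, we set
\begin{equation}\label{E:A}
\begin{gathered}
q=\frac X{2m}+w(s\varphi-c)\nu,\qquad b=\frac{ws}\varphi,\qquad \kappa=\omega-3c,\\
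A_S=cw\nu+m_Sq-\frac X{2S},\qquad A_N=cw\nu+m_Nq .
\end{gathered}
\end{equation}
The undifferentiated terms of our energy identity will add up to
\begin{align}
\cI={}&\big(w^2-\tfrac34P\big)(S+N)-S|A_S|^2-(N-\phi^2)|A_N|^2-\phi^2|A_N+b\nu|^2\notag\\
&+\frac34Pm+\frac{3|X|^2}{4S}+(A_S+A_N-3cw\nu)\cdot X+\frac{\omega P}4\Theta-\frac{\kappa Pm\varphi}{2s}.\label{E:I}
\end{align}

\begin{proposition}\label{P:alg}
Let $\delta$ be small. If $c<1/\sqrt3$, then $m=S-N$ nearby and $n=N/m<\frac12$. In all cases
\begin{equation}\label{E:Ibound}
\cI\ge\big(\tfrac1{200}\mathbf 1_{\{N\ge S\}}-C\delta\big)(w^2+P)(S+N),
\end{equation}
with $C$ independent of $\omega$.
\end{proposition}

\begin{proof}
{\bf Step 1. An identity.}
Expand \eqref{E:I}, using $Sm_S+Nm_N=m$, $S+N=m(1+2n)$, $\phi^2b=mws\varphi$ and $\phi^2b^2=mw^2s^2$. The terms containing $P$ add up to $mP(\omega c-3)(sn-c\varphi)/2s$. The others add up to
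\[
2msw^2(sn-c\varphi)+(2m_S+m_N)\,q\cdot X-2mw(c+m_Ns\varphi)\,q\cdot\nu-(Sm_S^2+Nm_N^2)|q|^2 .
\]
Expressing $X$ through $q$, we obtain
\begin{equation}\label{E:Ired}
\frac{\cI}m=(sn-c\varphi)\Big(2sw^2+\frac{\omega c-3}{2s}P\Big)+\mathcal C|q|^2-2\Gamma w\,q\cdot\nu,
\end{equation}
where
\[
\mathcal C=2(2m_S+m_N)-\frac{Sm_S^2+Nm_N^2}m,\qquad \Gamma=c(1+m_N)+2(m_S+m_N)(s\varphi-c).
\]
In Steps 2 and 3 we take $\delta=0$ and treat the three closed linear pieces of $m$. On them we have the following values.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
&m&\text{range of }N/m&2n&\mathcal C\\\hline
\text{(i)}&S-N&(0,\frac23]&2N/m&1-2n\\
\text{(ii)}&\frac34S-\frac38N&[\frac23,\frac73]&\frac32N/m+\frac13&\frac32-\frac{27}{64}N/m\ge\frac12\\
\text{(iii)}&\frac25S&[\frac73,\infty)&N/m+\frac32&\frac65
\end{array}
\]

\smallskip\noindent{\bf Step 2. The case $c<1/\sqrt3$.}
Here $2n^2<\varphi^2\le N/m$. On pieces (ii) and (iii) we have $(2n)^2>2N/m$. So we are on piece (i), and $n<\frac12$. Then $sn=c\varphi$, $\Gamma=0$ and $\mathcal C>0$, which gives $\cI\ge0$.

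\smallskip\noindent{\bf Step 3. The case $c=1/\sqrt3$.}
Put $v=cw$, $z=X/2m$, $d=\sqrt2\varphi-1\ge-1$ and $E=2n-1-d$. Then
\[
E=\tfrac2s(sn-c\varphi)\ge0,\qquad q=z+dv\nu,\qquad N/m=Y+\tfrac12(1+d)^2,\qquad|z|^2\le\tfrac14PY.
\]
Since $\omega c-3\ge2\sqrt3-3>\frac49$, identity \eqref{E:Ired} gives
\begin{equation}\label{E:Icap}
\frac{\cI}m\ge E\Big(2v^2+\frac P9\Big)+\mathcal C|q|^2-2\big(1+m_N+2(m_S+m_N)d\big)\,v\,q\cdot\nu .
\end{equation}

\emph{Piece (i).} The last term vanishes, and $\mathcal C=-t$ with $t=2n-1\le\frac13$. We may assume that $t>0$. Then $Y=\frac t2-d-\frac{d^2}2\le E-\frac{d^2}2$. By the Cauchy--Schwarz inequality,
\[
|q|^2\le\Big(\frac94Y+\frac{d^2}2\Big)\Big(\frac P9+2v^2\Big)\le\frac94E\Big(\frac P9+2v^2\Big).
\]
Since $\frac94t<1$, we get $\cI\ge0$.

\emph{Piece (ii).} Here $E=\frac32Y+\frac34(d+\frac13)^2$. Using $\mathcal C\ge\frac12$ and $P\ge4|z|^2/Y$ in \eqref{E:Icap}, we find
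\[
\frac{\cI}m\ge a_1|z|^2-2\Big(\frac58+\frac d4\Big)v\,z\cdot\nu+a_2v^2,
\]
where
\[
a_1=\frac76+\frac{(d+\frac13)^2}{3Y},\qquad a_2=3Y+\frac16-\frac d4+\frac{d^2}2\ge3Y+\frac18 .
\]
If $Y=0$, then $z=0$ and only the last term is present. Let $Y>0$. For $d\ge0$, the Cauchy--Schwarz inequality gives
\[
\sqrt{a_1a_2}\ge\sqrt{7/48}+d+\tfrac13>\tfrac58+\tfrac d4 .
\]
For $d<0$ we have $Y\ge\frac23-\frac12=\frac16$, so $a_1a_2\ge\frac76\cdot\frac23>(\frac58)^2\ge(\frac58+\frac d4)^2$. In both cases $\cI\ge0$.

\emph{Piece (iii).} Here $E=Y+1+\frac{d^2}2$. The last two terms in \eqref{E:Icap} add up to at least
\[
-\tfrac56\big(1+\tfrac45d\big)^2v^2\ge-\tfrac56\cdot\tfrac{57}{25}\big(1+\tfrac{d^2}2\big)v^2\ge-\tfrac{19}{10}Ev^2 .
\]
Moreover $n\ge\frac{23}{12}$ and $\varphi^2\le2n$. Hence $E\ge2n-2\sqrt n\ge n/2$ and $S+N\le3mn$. It follows that
\[
\cI\ge\tfrac16(S+N)\big(\tfrac1{30}w^2+\tfrac19P\big).
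\]
This proves \eqref{E:Ibound} for $\delta=0$.

\smallskip\noindent{\bf Step 4. The corners.}
Let $\delta>0$, and let $N/S$ lie within $\delta$ of a corner. At the corners $2n^2>N/m$, so $c=1/\sqrt3$ when $\delta$ is small. By \eqref{E:Ired} it suffices to take $\omega=6$. By homogeneity we may also take $S=1$ and $w^2+P=1$.

The right-hand side of \eqref{E:Ired} is a concave function of $(m_S,m_N)$. At the corner it is nonnegative for both one-sided gradients of $m$, and hence for all their convex combinations. The gradient of the mollified function is within $C\delta$ of such a combination. Multiplying $N$, $\phi$, $m$ and $X$ by factors $1+O(\delta)$ produces values at the corner that satisfy \eqref{E:adm}. All variables range over a bounded set on which \eqref{E:Ired} is Lipschitz. Therefore $\cI\ge-C\delta$.
\end{proof}

\section{The Spinor System}\label{S:system}

\subsection{Regularization of the pressure}
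Fix $t_1<0$ such that $\rho$ and $p$ are supported in the bounded open set $\Omega=\{U<t_1\}$. On $\overline\Omega$ we put
\[
P_\delta=P+\delta^2e^{-6U},\qquad\omega=\frac{2f+6\delta^2e^{-6U}}{P_\delta}.
\]
By \eqref{E:conf}, $6\le\omega\le C_\delta$ and $dP_\delta=-\omega P_\delta\,dU$. Outside $\Omega$ we put $\sqrt{P_\delta}=\delta e^{-3t_1}(2U/t_1-1)_+$. Thus $\sqrt{P_\delta}$ is Lipschitz and has support in a fixed compact set. Outside $\Omega$, it and its gradient are $O(\delta)$.

Let $0\le\vartheta\le1$ be a smooth function of $U$ that vanishes near the exceptional levels in Assumption~2. Set $\omega_\delta=6+\vartheta(U)(\omega-6)$. This function is Lipschitz on $\overline\Omega$. Since $\omega\,dU$ is closed,
\begin{equation}\label{E:omT}
d\omega_\delta\wedge dU=0 .
\end{equation}
This relation takes the place of an equation of state. The gradient of $U$ vanishes almost everywhere on each level set. By dominated convergence we can therefore choose $\vartheta$ so that
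\begin{equation}\label{E:err}
\mathcal E:=\mathbf 1_\Omega\,(\omega-\omega_\delta)\,w\sqrt{P_\delta}\qquad\text{satisfies}\qquad\|\mathcal E\|_{L^{3/2}}\le\delta .
\end{equation}

\subsection{Layers, norms and the connection}
Divide $[\min U,t_1]$ into $J$ intervals of length $h$. Let $\chi_j$ be the continuous function of $U$ that equals $0$ below the $j$th interval, equals $1$ above it, and is affine on it. For a multiplet $\Xi=(\epsilon,\xi,\zeta_1,\dots,\zeta_J)\ne0$ we put
\[
S_0=|\epsilon|^2,\qquad N_0=|\xi|^2+\sum_j|\zeta_j|^2,\qquad\Phi_0=\sum_j\chi_j|\zeta_j|^2,
\]
and
\[
S=S_0+\delta^2|\Xi|^2,\qquad N=N_0+\delta^2|\Xi|^2,\qquad\phi^2=\Phi_0+\delta^2|\Xi|^2 .
\]
The quantities in \eqref{E:defs} are now functions of $y$ and $\Xi$. We define
\[
\lambda=\sqrt{P_\delta m/S},\qquad X_i=\lambda\la\epsilon,\sigma_i\xi\ra,\qquad\cF=\tfrac12\Theta\,\nabla U+X .
\]
Since $|\xi|^2\le N-\phi^2$, condition \eqref{E:adm} holds with $P_\delta$ in place of $P$. We use \eqref{E:A} and \eqref{E:I} with $(P_\delta,\omega_\delta)$ in place of $(P,\omega)$. In particular $\kappa=\omega_\delta-3c>4$ on $\Omega$. The vectors $A_S$, $A_N$ and $b\nu$ are exactly the partial derivatives of $\cF$ with respect to $S$, $N$ and $\phi^2$, at fixed $\la\epsilon,\sigma_i\xi\ra$.

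With $\alpha=\sqrt{h\kappa}$, we define a metric connection on multiplets by
\begin{equation}\label{E:conn}
\tn\epsilon=\nabla\epsilon,\qquad\tn\xi=\nabla\xi+\alpha\sum_j\zeta_j\nabla\chi_j,\qquad\tn\zeta_j=\nabla\zeta_j-\alpha\,\xi\nabla\chi_j .
\end{equation}
It agrees with $\nabla$ outside $\Omega$. At a point of the $j$th layer only $\nabla\chi_j$ can be nonzero. There we abbreviate $\chi=\chi_j$ and $\zeta=\zeta_j$, so that $\nabla\chi=2w\nu/h$.

\subsection{The equation}
Define the multiplet-valued one-forms
\begin{gather*}
F_i=\Big(2(A_S)_i\,\epsilon+\lambda\sigma_i\xi,\ \ 2(A_N)_i\,\xi+\lambda\sigma_i\epsilon,\ \ \big(2(A_N+\chi_jb\nu)_i\,\zeta_j\big)_{j=1}^J\Big),\\
B_i=-F_i+\tfrac12\sigma_i\sigma_kF_k .
\end{gather*}
We have $\sqrt m\,|q|\le C(w+\sqrt{P_\delta})|\Xi|$ and $b\phi\le w\sqrt m$, and $m_N=0$ when $N\ge S$. Consequently
\begin{equation}\label{E:Fbound}
\sqrt S|A_S|+\sqrt N|A_N|+b\phi+|F|+|B|\le C(w+\sqrt{P_\delta})|\Xi|\le C\varpi|\Xi| .
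\end{equation}
In particular,
\begin{equation}\label{E:small}
\delta^2(|A_S|+|A_N|+b)\le C\delta\varpi .
\end{equation}
Our equation is
\begin{equation}\label{E:dirac}
\sigma_i\tn_i\Xi=\tfrac12\sigma_iF_i .
\end{equation}
Its nonlinear terms, extended by zero at $\Xi=0$, are continuous, odd and homogeneous of degree one. By Lemma~\ref{L:exist}, for each $\delta$ and $h$ there is a solution $\Xi\in\mathcal H$ with
\begin{equation}\label{E:norm}
\int\varpi^2|\Xi|^2=1 .
\end{equation}
We fix such a solution. Since $\nabla\Xi=0$ almost everywhere on $\{\Xi=0\}$, that set may be ignored in pointwise computations. Put
\[
\hn\Xi=\tn\Xi-B,\qquad\cZ=|\hn\Xi|+\varpi|\Xi| .
\]

\begin{lemma}[\textbf{Basic identities}]\label{L:ident}
We have
\begin{align}
\cQ(\tn\Xi)+\la F_i,\tn_i\Xi\ra\ge{}&\tfrac12|\hn\Xi|^2-S|A_S|^2-(N-\phi^2)|A_N|^2-\phi^2|A_N+b\nu|^2\notag\\
&+\tfrac34\lambda^2(|\epsilon|^2+|\xi|^2)+(A_S+A_N)\cdot X,\label{E:square}
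\end{align}
and
\begin{equation}\label{E:grad}
\begin{aligned}
\nabla S_0&=-2S_0A_S+X+2\la\epsilon,\hn\epsilon\ra,\\
\nabla N_0&=-2N_0A_N+X+2\la\xi,\hn\xi\ra+2\textstyle\sum_j\la\zeta_j,\hn\zeta_j\ra,\\
\nabla^T\Phi_0&=-2\Phi_0A_N^T+2\textstyle\sum_j\chi_j\la\zeta_j,\hn^T\zeta_j\ra .
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{E:twisted}
\int\cQ(\tn\Xi)+\tfrac18R|\Xi|^2-\mathbf 1_\Omega\la\zeta,\sigma(\nabla\chi)\sigma(\nabla^T\alpha)\xi\ra=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sigma_iB_i=\frac12\sigma_iF_i$. Hence $B$ is the critical point of $\Pi\mapsto\cQ(\Pi)+\la F_i,\Pi_i\ra$, and \eqref{E:dirac} says that $\sigma_i\hn_i\Xi=0$. The left-hand side of \eqref{E:square} therefore equals
\[
\tfrac12|\hn\Xi|^2-\tfrac12|F|^2+\tfrac14|\sigma_iF_i|^2 .
\]
Each component of $F_i$ has the form $2a_i\psi+\lambda\sigma_i\psi'$. It contributes
\[
-|a|^2|\psi|^2+\tfrac34\lambda^2|\psi'|^2+\lambda\la\psi,\sigma(a)\psi'\ra
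\]
to the last two terms. By convexity, $|A_N+\chi_jb\nu|^2\le(1-\chi_j)|A_N|^2+\chi_j|A_N+b\nu|^2$. This gives \eqref{E:square}.

The corresponding component of $B_i$ is
\begin{equation}\label{E:B}
-2a_i\psi+\sigma_i\sigma(a)\psi+\tfrac12\lambda\sigma_i\psi' .
\end{equation}
Its inner product with $2\psi$ is $-2a_i|\psi|^2+\lambda\la\psi,\sigma_i\psi'\ra$. The connection terms cancel in $\nabla N_0$, and they have no tangential part. This gives \eqref{E:grad}.

Finally, the connection terms in \eqref{E:conn} are proportional to $\nu$, so they make no quadratic contribution to $\cQ$. Thus
\[
\cQ(\tn\Xi)-\cQ(\nabla\Xi)=\alpha\sum_j\nabla_k\chi_j\,\nabla_i\la\zeta_j,\sigma_{ik}\xi\ra .
\]
The antisymmetric tensor $\alpha\la\zeta_j,\sigma_{ik}\xi\ra$ belongs to $W^{1,1}(\Omega)$. Extend it to a compactly supported $W^{1,1}$ tensor. Its divergence then integrates to zero against the gradient $\nabla\chi_j$, which vanishes outside $\Omega$. So the right-hand side has the same integral as
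\[
-\sum_j\nabla_i\alpha\,\nabla_k\chi_j\la\zeta_j,\sigma_{ik}\xi\ra=\mathbf 1_\Omega\la\zeta,\sigma(\nabla\chi)\sigma(\nabla^T\alpha)\xi\ra .
\]
Now \eqref{E:twisted} follows from Lemma~\ref{L:witten}.
\end{proof}

\section{Estimates for Tangential Derivatives}\label{S:tan}

The curvature term in \eqref{E:twisted} will produce the expression
\[
\cJ=-\frac\varphi{2s}\Big(\nabla^T\kappa\cdot X+\frac{|\xi|^2}{4\kappa}|\nabla^T\kappa|^2\Big)\qquad\text{on }\Omega\cap\{w>0\}.
\]
It is not small. The point is that, by \eqref{E:grad}, the undifferentiated part of $\nabla^T\kappa$ is a \emph{negative} multiple of $X^T$.

\begin{proposition}\label{P:tan}
We have $\cJ\ge-\frac37|\hn\Xi|^2-C\delta\cZ^2$.
\end{proposition}

\begin{proof}
By \eqref{E:omT}, $\nabla^T\kappa=-3\nabla^Tc$. This vanishes almost everywhere on $\{c=1/\sqrt3\}$. By Proposition~\ref{P:alg} we may therefore assume that
\[
m=S-N,\qquad N=mn,\qquad S=m(1+n),\qquad n<\tfrac12,\qquad c/s=n/\varphi .
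\]
Let
\[
G=\log(c/s)=\log N-\tfrac12\log(S-N)-\tfrac12\log\phi^2,
\]
so that $\nabla c=cs^2\nabla G$. The partial derivatives of $G$ with respect to $S$, $N$ and $\phi^2$ are
\[
G_1=-\frac1{2m},\qquad G_2=\frac1m\Big(\frac1n+\frac12\Big),\qquad G_3=-\frac1{2\phi^2}.
\]
Each of them is $O(\phi^{-2})$.

We have $A_S^T=(\frac1{2m}-\frac1{2S})X^T$ and $A_N^T=-X^T/2m$. By \eqref{E:grad}, the parts of $\nabla^TS$, $\nabla^TN$ and $\nabla^T\phi^2$ that do not involve $\hn\Xi$ are
\[
(1-n)X^T,\qquad(1+n)X^T,\qquad\varphi^2X^T,
\]
up to errors $O(\delta^2|\Xi|\cZ)$. Since $\phi\ge\delta|\Xi|$, it follows that
\begin{equation}\label{E:gradG}
\nabla^TG=\frac kmX^T+e,\qquad k=\frac1n+\frac12+n,\qquad e=2\la\Xi_G,\hn^T\Xi\ra+O(\delta\cZ/\phi),
\end{equation}
where $\Xi_G=\big(G_1\epsilon,\,G_2\xi,\,((G_2+\chi_jG_3)\zeta_j)_j\big)$. By convexity in $\chi_j$,
\[
4|\Xi_G|^2\le4\big(G_1^2S+G_2^2(N-\phi^2)+(G_2+G_3)^2\phi^2\big)=\frac Lm,\qquad L=3+2n+\varphi^{-2}.
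\]
Hence $m|e|^2\le L\,(|\hn\Xi|+C\delta\cZ)^2$.

We now eliminate $X^T$ from $\cJ$ by means of \eqref{E:gradG}. This gives
\[
\cJ=\frac{3mns^2}{2k}\Big((1-\beta)|\nabla^TG|^2-\nabla^TG\cdot e\Big),\qquad\beta=\frac{3cs^2k|\xi|^2}{4\kappa m}.
\]
Here $cs^2\le\frac25$, $\kappa\ge4$ and $k|\xi|^2/m\le kn\le\frac32$, so $\beta\le\frac18$. The expression in parentheses is thus at least $-\frac27|e|^2$, and
\[
\cJ\ge-\frac37\,\frac{ns^2L}k\,(|\hn\Xi|+C\delta\cZ)^2 .
\]
Finally, $ns=c\varphi$ and $n^2(3+2n)\le1$, so that
\[
\frac{ns^2L}k=\frac{c^2+s^2n^2(3+2n)}{1+\frac12n+n^2}\le1 .\qedhere
\]
\end{proof}

\section{The Energy Estimate}\label{S:energy}

Within one layer, the transfer from $\xi$ to $\zeta_j$ and the growth of the weight $\chi_j$ take place simultaneously. This creates terms whose average over the layer vanishes. We remove them with the corrector
\[
\cF'=\sum_j\chi_j(1-\chi_j)\Big\{\frac s{2\varphi}\big(2\alpha\la\zeta_j,\xi\ra+\alpha^2(1-\chi_j)|\xi|^2\big)\nabla U-\frac12\alpha^2X\Big\},
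\]
which is a compactly supported $W^{1,1}$ vector field. Let $\mathcal L$ be the sum of the integrand in \eqref{E:twisted} and $\dv(\cF+\cF')$. Define
\[
\mathcal D=|\hn\Xi|^2+\big|\lambda\xi-S^{-1}\sigma(X)\epsilon\big|^2+\mathbf 1_{\{N\ge S\}}(w^2+P_\delta)|\Xi|^2 .
\]

\begin{lemma}[\textbf{Pointwise estimate}]\label{L:point}
If $\delta$ is small, and $h$ is small in terms of $\delta$, then
\[
\mathcal L\ge\tfrac1{200}\mathcal D-C\delta\cZ^2-\mathcal E|\Xi|^2 .
\]
\end{lemma}

\begin{proof}
In Steps 1--4 we work in $\Omega$, where $\varpi$ is bounded below.

\smallskip\noindent{\bf Step 1. The divergence of $\cF$.}
By the chain rule,
\[
\dv\cF=\tfrac12f\Theta-\omega w\,X\cdot\nu+A_S\cdot\nabla S+A_N\cdot\nabla N+b\nu\cdot\nabla\phi^2+\lambda\nabla_i\la\epsilon,\sigma_i\xi\ra .
\]
We express $\nabla$ through $\tn$. The terms containing $\delta^2\nabla|\Xi|^2$ are $O(\delta\cZ^2)$ by \eqref{E:small}. Hence
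\begin{align}
\dv\cF={}&\tfrac12f\Theta-\omega w\,X\cdot\nu+\la F_i,\tn_i\Xi\ra+O(\delta\cZ^2)\notag\\
&+\frac{2w}h\Big(b|\zeta|^2+2b\alpha\chi\la\zeta,\xi\ra-\alpha\lambda\la\zeta,\sigma(\nu)\epsilon\ra\Big).\label{E:divF}
\end{align}
Since $\omega\ge\omega_\delta$, the first two terms satisfy
\begin{equation}\label{E:first}
\tfrac12f\Theta-\omega w\,X\cdot\nu\ge\tfrac14\omega_\delta P_\delta\Theta-\omega_\delta w\,X\cdot\nu-(C\delta^2+\mathcal E)|\Xi|^2 .
\end{equation}

\smallskip\noindent{\bf Step 2. The divergence of $\cF'$.}
Put
\[
\tau=\zeta+\alpha(1-\chi)\xi,\qquad\cT=\cZ+h^{-1/2}w|\tau| .
\]
Then $w|\zeta|\le C_\delta h^{1/2}\cT$. Therefore
\[
|\nabla\epsilon|+|\nabla\xi|\le C_\delta\cT,\qquad|\nabla S|+|\nabla N|+|\nabla\phi^2|\le C_\delta h^{-1/2}|\Xi|\cT .
\]
The coefficients $s/\varphi$, $\sqrt\kappa$ and $\lambda$ are bounded Lipschitz functions of $y$ and of $(S,N,\phi^2)/(S+N)$, with bounds depending on $\delta$. Their gradients are thus at most $C_\delta h^{-1/2}\cT/|\Xi|$. In $\cF'$ they multiply expressions of size at most $C_\delta h|\Xi|\cT$. So the terms of $\dv\cF'$ in which a coefficient is differentiated are $O_\delta(h^{1/2}\cT^2)$.

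The same bound holds for the terms containing $\Delta U$, $\nabla\epsilon$, $\nabla\xi$ or $\tn\zeta$. What remains comes from differentiating the explicit factors $\chi$, and from the part $\alpha\xi\nabla\chi$ of $\nabla\zeta$. Since $\frac s{2\varphi}\nabla U=b\nu$, we get
\begin{equation}\label{E:divF'}
\dv\cF'=\frac{2w}h\Big(2b\alpha(1-2\chi)\la\zeta,\xi\ra+b\alpha^2(1-\chi)^2|\xi|^2-\tfrac12\alpha^2(1-2\chi)X\cdot\nu\Big)+O_\delta(h^{1/2}\cT^2).
\end{equation}

\smallskip\noindent{\bf Step 3. Completion of the square.}
Assume that $w>0$, and put
\[
\eta=\sigma(\nu)\big(\alpha\lambda\epsilon+\sigma(\nabla^T\alpha)\xi\big).
\]
The terms with the factor $2w/h$ in \eqref{E:twisted}, \eqref{E:divF} and \eqref{E:divF'} add up to
\[
\frac{2w}h\Big(b|\tau|^2-\la\tau,\eta\ra+\tfrac12\alpha^2X\cdot\nu\Big)=\mathcal S-\frac\varphi{2sh}|\eta|^2+\kappa w\,X\cdot\nu,
\]
where
\[
\mathcal S=\frac{2s}{h\varphi}\Big|w\tau-\frac\varphi{2s}\eta\Big|^2 .
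\]
Since $\alpha^2=h\kappa$ and $\lambda^2|\epsilon|^2\le P_\delta m$,
\[
-\frac\varphi{2sh}|\eta|^2=-\frac{\kappa\varphi}{2s}\lambda^2|\epsilon|^2+\cJ\ge-\frac{\kappa P_\delta m\varphi}{2s}+\cJ .
\]
By \eqref{E:grad} we have $|\nabla^T\kappa|\le C_\delta\cZ/|\Xi|$, and hence $|\eta|\le C_\delta h^{1/2}\cZ$. It follows that $\cT^2\le C_\delta(\mathcal S+\cZ^2)$. For small $h$, the error in \eqref{E:divF'} is therefore at most $\mathcal S+\delta\cZ^2$ in absolute value. By Proposition~\ref{P:tan}, the terms with the factor $2w/h$ and this error together are at least
\begin{equation}\label{E:exit}
\kappa w\,X\cdot\nu-\frac{\kappa P_\delta m\varphi}{2s}-\frac37|\hn\Xi|^2-C\delta\cZ^2 .
\end{equation}
This lower bound also holds where $w=0$, because there the terms in question vanish and $\cT=\cZ$.

\smallskip\noindent{\bf Step 4. Summation.}
We have
\[
\tfrac18R|\Xi|^2=(w^2-\tfrac34P_\delta)(S+N)+O(\delta^2|\Xi|^2),\qquad\lambda^2|\epsilon|^2=P_\delta m+O(\delta^2|\Xi|^2).
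\]
Since $|\epsilon|^2\le S$, we also have
\[
\lambda^2|\xi|^2\ge|X|^2/S+\big|\lambda\xi-S^{-1}\sigma(X)\epsilon\big|^2 .
\]
We add \eqref{E:square}, \eqref{E:first} and \eqref{E:exit}, use $\kappa-\omega_\delta=-3c$, and compare with \eqref{E:I}. The result is
\[
\mathcal L\ge\cI+\tfrac1{14}|\hn\Xi|^2+\tfrac34\big|\lambda\xi-S^{-1}\sigma(X)\epsilon\big|^2-C\delta\cZ^2-\mathcal E|\Xi|^2 .
\]
Proposition~\ref{P:alg} now gives the claim in $\Omega$.

\smallskip\noindent{\bf Step 5. The exterior.}
Outside $\Omega$ we have $f=P=0$, $\tn=\nabla$ and $\cF'=0$. The function $\sqrt{P_\delta}$ and its gradient are $O(\delta)$, with support in a fixed compact set. Thus $\dv\cF=\la F_i,\nabla_i\Xi\ra+O(\delta\cZ^2)$. By \eqref{E:square} and \eqref{E:Fbound},
\[
\mathcal L\ge\tfrac12|\hn\Xi|^2+\cI\big|_{P=0,\,X=0}-C\delta\cZ^2 .
\]
We apply Proposition~\ref{P:alg} once more. The terms of $\mathcal D$ that contain $\lambda$, $X$ or $P_\delta$ are $O(\delta^2\cZ^2)$ here, so the claim follows.
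\end{proof}

\begin{proposition}[\textbf{Energy estimate}]\label{P:energy}
With $\delta$ and $h$ as in Lemma~\ref{L:point}, we have $\int\mathcal D\le C\delta$.
\end{proposition}

\begin{proof}
Write $\Xi=a\Xi_0+\Xi'$ with $\Xi'\in\dot H^1$, and let $u=|\Xi|$. Since $\tn$ is a metric connection,
\begin{equation}\label{E:kato}
|\nabla u|\le|\tn\Xi|\le|\hn\Xi|+C\varpi u .
\end{equation}
Also $u-|a|\in L^6$. The Sobolev inequality therefore gives
\begin{equation}\label{E:sob}
a^2+\big\|u-|a|\big\|_{L^6}^2\le C\int\cZ^2 .
\end{equation}
By \eqref{E:twisted}, $\int\mathcal L=\int\dv\cF$. Since $S+N-m\le2N$, we have $\Theta\le C|\Xi|\sqrt N$. Near infinity, then,
\[
|\cF|\le C\varpi(|a|+|\Xi'|)(\delta|a|+|\Xi'|).
\]
Integrate $\dv\cF$ against a cutoff at radius $r$ and let $r\to\infty$. The terms containing $\Xi'\in L^6$ tend to zero, and we obtain $\int\mathcal L\le C\delta a^2$. Lemma~\ref{L:point}, together with \eqref{E:err}, \eqref{E:sob} and \eqref{E:norm}, now yields
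\[
\int\mathcal D\le C\delta\int\cZ^2\le C\delta\Big(1+\int\mathcal D\Big).
\]
The integrals are finite, so the claim follows for small $\delta$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

\noindent{\bf Step 1. The limiting spinor.}
Let $\delta\to0$, with $h=h(\delta)$ as in Lemma~\ref{L:point}. Write $\epsilon_\delta$ for the first component of $\Xi$, and $u_\delta=|\Xi|$. By \eqref{E:norm}, \eqref{E:kato}, \eqref{E:sob} and Proposition~\ref{P:energy}, a subsequence satisfies $u_\delta\to u$ and $\epsilon_\delta\to\epsilon$, weakly in $H^1_{\rm loc}$ and strongly in $L^2(\varpi^2)$. In the limit,
\[
\int\varpi^2u^2=1,\qquad|\nabla u|\le C\varpi u .
\]
The functions $\log(u+t)$, $t>0$, are then uniformly Lipschitz, so $u$ is positive everywhere.

On $\{N<S\}$ we have $u_\delta^2\le2|\epsilon_\delta|^2$. Hence $\int w^2u_\delta^2\le2\int w^2|\epsilon_\delta|^2+C\delta$. Since $w\not\equiv0$, it follows that $\epsilon\not\equiv0$.

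Define vector fields by
\[
\mathfrak a_\delta=-2A_S,\qquad\mathfrak b_\delta=A_S+\frac X{2S}\qquad\text{on }\{N<S\},
\]
and by zero elsewhere. They are bounded by $C\varpi$. Using \eqref{E:B} on $\{N<S\}$ and \eqref{E:Fbound} on $\{N\ge S\}$, we get
\[
\big|\nabla_i\epsilon_\delta-(\mathfrak a_\delta)_i\epsilon_\delta-\sigma_i\sigma(\mathfrak b_\delta)\epsilon_\delta\big|^2\le C\mathcal D .
\]
Passing to weak-$*$ limits of $\mathfrak a_\delta$ and $\mathfrak b_\delta$, we obtain
\begin{equation}\label{E:limit}
\nabla_i\epsilon=\mathfrak a_i\epsilon+\sigma_i\sigma(\mathfrak b)\epsilon,\qquad|\mathfrak a|+|\mathfrak b|\le C\varpi .
\end{equation}
As before, $\epsilon$ is locally Lipschitz and vanishes nowhere.

\smallskip\noindent{\bf Step 2. Conformal flatness.}
By \eqref{E:limit}, the unit spinor $\hat\epsilon=\epsilon/|\epsilon|$ satisfies $\nabla_i\hat\epsilon=\mathfrak b_k\sigma_{ik}\hat\epsilon$. In three dimensions a unit spinor determines an orthonormal coframe $(e^1,e^2,e^3)$, in which it has fixed constant components. The last equation says that the connection forms of this coframe are, up to a common sign, $2(\mathfrak b_ke^i-\mathfrak b_ie^k)$. Equivalently,
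\[
de^i=\theta\wedge e^i
\]
for a one-form $\theta$ with $|\theta|\le C\varpi$. Taking $d$ gives $d\theta\wedge e^i=0$ for all $i$, so $\theta$ is closed.

Hence $\theta=-d\log\Lambda$ for a Lipschitz function $\Lambda$ that is bounded between positive constants. Then $\Lambda e^i=dx^i$. The map $x:M\to\R^3$ is a local $C^{1,1}$ diffeomorphism, and it pulls the Euclidean metric back to the complete metric $\Lambda^2\gamma$. It is therefore a global diffeomorphism, and $\gamma=\Lambda^{-2}|dx|^2$.

\smallskip\noindent{\bf Step 3. The level sets.}
In the coordinates $x$, the first equation of \eqref{E:conf} reads
\[
\partial_i\partial_k\Lambda=2\Lambda\,\partial_iU\,\partial_kU+\beta\,\delta_{ik},\qquad\beta=\frac{|\partial\Lambda|^2-P}{2\Lambda}-\frac\Lambda2|\partial U|^2 .
\]
This holds in distributions. It shows that $\Lambda$ is locally $C^{1,1}$, so $\beta$ is locally Lipschitz. Since $d(d\,\partial_k\Lambda)=0$,
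\[
2\,d(\Lambda\partial_kU)\wedge dU+d\beta\wedge dx^k=0,\qquad k=1,2,3 .
\]
Consider a point where $dU\ne0$. Evaluating on two vectors tangent to the level set shows that $d\beta$ is a multiple of $dU$. Evaluating on a tangent vector $Z$ and a normal vector then shows that $\partial_Z(\Lambda\,\partial U)$ is a multiple of $Z$, with a factor independent of $Z$.

The vector $\Lambda\,\partial U$ is normal to the level set, and its Euclidean length is $|\nabla U|$. We conclude that $|\nabla U|$ is locally a function of $U$ on $\{dU\ne0\}$, and that the level sets are umbilic there. Umbilicity is conformally invariant, so it holds for $\gamma$ as well.

\smallskip\noindent{\bf Step 4. Spherical symmetry.}
Since $\mathsf M>0$, the function $U$ has no critical points near infinity. Let $t_*<0$ be its largest critical value. For $t_*<t<0$ the level sets $\{U=t\}$ are diffeomorphic to $S^2$. They are umbilic, so they are round spheres in the coordinates $x$. They are connected, so $|\nabla U|$, $P$ and $f=-\frac12dP/dU$ are functions of $U$ on $\{U>t_*\}$.

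Let $\ell=\int dU/|\nabla U|$. Then $|\nabla\ell|=1$, and $H=\Delta\ell$ is a function of $\ell$. By umbilicity, $\nabla^2\ell=\frac12H(\gamma-d\ell^2)$. Following the flow of $\nabla\ell$, we find that
\[
\gamma=d\ell^2+r(\ell)^2\gamma_0\qquad\text{on }\{U>t_*\},
\]
for a fixed metric $\gamma_0$ on $S^2$. By the Gauss equation and \eqref{E:conf}, a distant level set has the constant curvature $\frac14H^2-|\nabla U|^2$. So $\gamma_0$ is round.

The set $K=\{U\le t_*\}$ is an intersection of nested closed Euclidean balls, so it is a closed ball or a point. Suppose that it is a ball of positive radius. It contains a critical point at which $U=t_*$. If this point is interior, then $U$ is constant on $K$ by the strong maximum principle. If it lies on $\partial K$, we recall that $|\nabla U|$ is constant on $\partial K$. In both cases $\nabla U=0$ on $\partial K$, and so $\int_Kf=0$. Then $f=P=0$ on $K$. Outside $K$ the function $P\ge0$ is nonincreasing in $U$, so $P\equiv0$ and $f\equiv0$. We have excluded this case.

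Hence $K$ is a point. Therefore $\gamma$, $U$, $P$ and $f$ are spherically symmetric, and so are $g$, $V$, $p$ and $\rho$. Since $P$ is nonincreasing in $U$, the set $\{p>0\}$ is a ball about the center. Outside this ball $\rho=0$ by \eqref{E:euler}, and the solution is Schwarzschild by Birkhoff's theorem. This proves Theorem~\ref{T:main}.\qed

\section{Pressures Larger than $\rho/3$}

Inside the fluid, $2f/P=3+\rho/p$. The upper bound in Assumption~3 enters the proof through the inequality $\omega\ge6$. Its essential use is in Step~3 of Proposition~\ref{P:alg}, where two requirements compete. The coefficient $\mathcal C=1-2n$ must be nonnegative wherever $c$ is below its cap, and this forces the cap to be at most $1/\sqrt3$. Where the cap is attained, we need $\omega c>3$. The dominant energy condition $p\le\rho$ gives only $\omega\ge4$, so it would require a different flux function. We have not proved Theorem~\ref{T:main} in that range.

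\end{document}
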